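\documentclass{amsart}
\usepackage[top=3cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fsum}{\bigoplus^{\rightarrow}}
\newcommand{\bsum}{\bigoplus^{\leftarrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}{Notation}

\numberwithin{equation}{section}

\begin{document}

\title{Fibered Knots, Left-Orders, and Surgeries on Berge Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the L-space conjecture for every Dehn surgery on every Berge knot. The main step is a construction of left-orders for surgeries on an arbitrary hyperbolic fibered knot in $S^3$. It shows, in particular, that on such a knot every surgery with slope between $-1$ and $1$ has left-orderable fundamental group.
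\end{abstract}

\maketitle

\section{Introduction and Motivation}
\label{sec:Introduction}

Fibered knots and tunnel number one knots meet in the study of Dehn surgery. A knot with a lens space surgery is fibered \cite{Ni}. The Berge Conjecture predicts that it is one of the knots constructed by Berge \cite{Ber}, all of which have tunnel number one. With these knots as motivation, Rathbun showed that the tunnel of a tunnel number one, fibered link can be placed in a fiber \cite{Rat}. Li, Moriah, and Pinsky have since proved the Berge Conjecture for knots of tunnel number one \cite{LMP}. This paper concerns all the other surgeries on such knots.

The central question about these surgeries is the L-space conjecture of Boyer, Gordon, and Watson \cite{BGW} and Juh\'asz \cite{Juh}. It asserts that three conditions on an irreducible rational homology sphere are equivalent: its fundamental group is left-orderable, it has a co-orientable taut foliation, and it is not an L-space. If a knot of genus $g \geq 1$ has a positive lens space surgery, then $r$-surgery on it is an L-space exactly when $r \geq 2g-1$ \cite{OS2}. So the conjecture calls for an order and a foliation at every slope below $2g-1$.

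Much work has gone into constructing them. Roberts found foliations on all surgeries with $|r|<1$ on any hyperbolic fibered knot \cite{Rob}, and Krishna reached the bound $2g-1$ for closures of positive $3$-braids \cite{Kri}. Orders have been harder to find. Culler and Dunfield obtained intervals of orderable slopes under hypotheses on the Alexander polynomial \cite{CuD}. Zung \cite{Zun} and Zhao \cite{Zha} obtained orders for monodromies whose invariant foliations are orientable, a class that includes the $(-2,3,2k+1)$-pretzel knots. In the other direction, Li proved that a left-order on a manifold of Heegaard genus two gives a taut foliation \cite{Li}. To our knowledge, the conjecture has remained open for the Berge knots as a class. We settle this case.

\begin{theorem}
\label{theorem:Berge}
Let $K$ be a Berge knot of genus $g \geq 1$, mirrored if necessary so that it has a positive lens space surgery. Let $r \in \QQ$, and suppose that $S^3_r(K)$ is irreducible. Then the following are equivalent:
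\begin{enumerate}
\item $r<2g-1$;
\item $\pi_1(S^3_r(K))$ is left-orderable;
\item $S^3_r(K)$ has a co-orientable taut foliation;
\item $S^3_r(K)$ is not an L-space.
\end{enumerate}
\end{theorem}

The fibration supplies the orders, and the tunnel allows Li's theorem to turn them into foliations. The first step works for every hyperbolic fibered knot, with no hypothesis on the Alexander polynomial or on orientability. After mirroring, the degeneracy slope of such a knot is either $\infty$ or an integer $d \geq 2$.

\begin{theorem}
\label{theorem:Main}
Let $K \subset S^3$ be a hyperbolic fibered knot of genus $g$ whose degeneracy slope is a positive integer $d$. Let $r \in \QQ$, with $r \neq d \pm 2$. Then $\pi_1(S^3_r(K))$ is left-orderable in each of the following cases:
\begin{enumerate}
\item $r<d/2$;
\item $r<2g-1<d$;
\item $d<2g-1<r$.
\end{enumerate}
\end{theorem}

We draw three further consequences. The first gives orders on the interval of slopes that Roberts foliated for all these knots. The second does not depend on the Berge Conjecture.

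\begin{corollary}
\label{cor:Interval}
If $K \subset S^3$ is any hyperbolic fibered knot, then $\pi_1(S^3_r(K))$ is left-orderable for every rational $r \in (-1,1)$. If the degeneracy slope is a positive integer, this holds for every rational $r<1$.
\end{corollary}

\begin{corollary}
\label{cor:Lens}
If $K \subset S^3$ is a knot of genus $g \geq 1$ with a positive lens space surgery, then $\pi_1(S^3_r(K))$ is left-orderable for every rational $r<2g-1$.
\end{corollary}

\begin{corollary}
\label{cor:Tunnel}
Let $K$ be a hyperbolic, tunnel number one, L-space knot of genus $g$. Then its degeneracy slope is an integer $d \geq 2g-1$. If $d \geq 2g+1$, then the four conditions of Theorem \ref{theorem:Berge} are equivalent for every irreducible surgery on $K$.
\end{corollary}

We do not reach all L-space knots, because we cannot prove that $d \geq 2g+1$ for every hyperbolic one. By Theorem \ref{theorem:Main}(3), a hyperbolic L-space knot with $d<2g-1$ would disprove the L-space conjecture.

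The proof uses the tree dual to the stable lamination. Calegari and Dunfield built circle actions from laminations by assembling local circular orders \cite{CaD}. The idea of changing such an action by rearranging the directions at a vertex of the tree is due to Boyer, Gordon, and Hu, who call it recalibration \cite{BGH}. For a given surgery, the rearrangement that we need may put several directions in the same place, so it is not a circular order on the directions. We get around this in two ways. We work on a line, where the different lifts of a direction can be placed independently. And we ask only that any three consecutive directions be kept apart, which turns out to be enough.

\section{Background and Definitions}
\label{sec:Definitions}

\subsection{Orders and L-Spaces}

\begin{note}
Throughout, $K \subset S^3$ is a nontrivial knot of genus $g$ with exterior $M$. We write $G=\pi_1(M)$, and $P$ for the peripheral subgroup generated by a standard meridian $\mu$ and longitude $\lambda$. If $r=p/q$ in lowest terms with $q>0$, and $\alpha=\mu^p\lambda^q$, then $\pi_1(S^3_r(K))=G/\langle\langle\alpha\rangle\rangle$.
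\end{note}

\begin{definition}
A nontrivial group is \emph{left-orderable} if it has a total order that is invariant under left multiplication.
\end{definition}

The group of order-preserving bijections of $\QQ$ is left-orderable. By Cantor's theorem, a nonempty, countable, dense linear order without endpoints is isomorphic to $\QQ$. We write $X \oplus X'$ for the disjoint union of two ordered sets, ordered so that $X<X'$. We use the same symbol for sums indexed by any ordered set.

\begin{definition}
A rational homology sphere $Y$ is an \emph{L-space} if $\widehat{HF}(Y)$ has rank $|H_1(Y;\ZZ)|$. A nontrivial knot is an \emph{L-space knot} if some positive surgery on it is an L-space.
\end{definition}

\subsection{Tunnels}

\begin{definition}
The knot $K$ has \emph{tunnel number one} if $M$ contains a properly embedded arc whose exterior is a handlebody. It is a \emph{Berge knot} if it lies on a genus two Heegaard surface of $S^3$ and is primitive in both handlebodies.
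\end{definition}

Every surgery on a tunnel number one knot has Heegaard genus at most two. A Berge knot has tunnel number one and has a lens space surgery \cite{Ber}.

\subsection{Fibered Knots}
\label{subsec:Fibered}

Let $K$ be hyperbolic and fibered, with fiber $F$, so that its monodromy is pseudo-Anosov. We recall the standard picture; see \cite{CaB} and \cite[Chapter 11]{Kap}.

Give the interior of $F$ a complete hyperbolic metric of finite area, with universal cover $\HH^2$. The action of $G$ on $\pi_1(F)$ by conjugation induces an orientation-preserving action of $G$ on the circle at infinity $S^1$. We call the parabolic fixed points of $\pi_1(F)$ \emph{cusps}. They form a countable dense set on which $\pi_1(F)$ acts transitively, and $P$ is the stabilizer in $G$ of a cusp $c_0$. Orient $S^1$ so that $\lambda$ moves the points of $S^1 \setminus \{c_0\}$ in the positive direction.

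Lift the stable geodesic lamination to $\HH^2$. Its complementary regions are of two kinds. Some are finite ideal polygons. In addition, for each cusp $c$ there is a region that contains a horoball at $c$. Its sides $\ell_b$, $b \in \ZZ$, occur in order along $S^1 \setminus \{c\}$, and consecutive sides are asymptotic.

Let $T$ be the dual $\RR$-tree. Its points are the closures of the complementary regions, together with the leaves that are not sides of regions. The group $G$ acts on $T$ by homotheties. We regard each cusp as a point of $T$ by identifying it with its region.

\begin{definition}
A \emph{direction} at $x \in T$ is a component $D$ of $T \setminus \{x\}$. It consists of everything behind a geodesic, which is a side of $x$ or is $x$ itself. Let $A(D) \subset S^1$ be the open arc behind this geodesic. At a cusp, the direction behind $\ell_b$ is denoted $D_b$, and we call $D_b$ and $D_{b+1}$ \emph{adjacent}.
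\end{definition}

Distinct directions at one point have disjoint arcs. If $u$ lies in the direction $D$ at $x$, and $D^-$ is the direction at $u$ containing $x$, then
\begin{equation}
\label{eq:Nest}
A(D) \text{ contains the interior of } S^1 \setminus A(D^-).
\end{equation}
Every direction contains a cusp, since the cusps are dense in $S^1$.

\begin{definition}
A segment $[x,x'] \subset T$ makes an \emph{illegal turn} at a cusp in its interior if the two directions that it uses there are not adjacent. A segment with no illegal turns is \emph{legal}.
\end{definition}

There is no restriction at points other than cusps.

\begin{lemma}
\label{lemma:Finite}
Every segment of $T$ makes only finitely many illegal turns.
\end{lemma}

\begin{proof}
Put a cusp at $\infty$ in the upper half-plane. The sides $\ell_b$ of its region are semicircles over consecutive intervals $[t_b,t_{b+1}]$, and this pattern is invariant under a horizontal translation. If $b' \geq b+2$, the distance from $\ell_b$ to $\ell_{b'}$ is at least the distance from $\ell_b$ to the vertical line over $t_{b+2}$. By periodicity, the latter has a positive lower bound. The same bound works at every cusp, because $\pi_1(F)$ acts by isometries.

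Now join $x$ to $x'$ by a compact geodesic arc in $\HH^2$. Each illegal turn of $[x,x']$ gives a subarc that crosses the region of a cusp between nonconsecutive sides. These subarcs have disjoint interiors and their lengths are bounded below, so there are finitely many.
\end{proof}

\begin{definition}
\label{def:Shift}
The group $P$ permutes the directions at $c_0$ and preserves their order. So there is a homomorphism $s : P \to \ZZ$ with $\gamma D_b=D_{b+s(\gamma)}$. Put $d=s(\lambda)$. This is the number of prongs of the stable foliation at the puncture, so $d \geq 1$. The kernel of $s$ is the \emph{degeneracy slope}.
\end{definition}

Thus $|s(\alpha)|$ is the intersection number of $\alpha$ with the degeneracy locus of the suspended stable lamination.

\subsection{Theorems}

We collect the results that we will quote. The first reduces our task to finding an action.

\begin{theorem}[\cite{BRW}]
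\label{theorem:BRW}
Let $Y$ be a closed, orientable, irreducible $3$-manifold. If $\pi_1(Y)$ has a nontrivial homomorphism to a left-orderable group, then $\pi_1(Y)$ is left-orderable.
\end{theorem}

In particular, $0$-surgery on a nontrivial fibered knot has left-orderable group, since it is an irreducible surface bundle over the circle.

\begin{theorem}[\cite{GO}]
\label{theorem:GO}
Let $K$ be hyperbolic and fibered, and let $\alpha \in P$ be primitive. If $|s(\alpha)| \geq 2$, then the filling of $M$ along $\alpha$ contains an essential lamination. Hence it is irreducible and has infinite fundamental group.
\end{theorem}

Since filling along $\mu$ gives $S^3$, we have $s(\mu) \in \{0,-1,1\}$. The degeneracy slope is then $\infty$, $d$, or $-d$, respectively, and mirroring exchanges the last two cases. In those cases the fractional Dehn twist coefficient is $\pm 1/d$, and $d \geq 2$; see \cite{KR1}.

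\begin{theorem}[\cite{Rob}; see also \cite{KR1}]
\label{theorem:Roberts}
Let $K$ be hyperbolic and fibered. If its degeneracy slope is $\infty$, then $S^3_r(K)$ has a co-orientable taut foliation for every $r \in \QQ$. If its degeneracy slope is $-d$, this holds for every rational $r>-1$.
\end{theorem}

\begin{theorem}[\cite{OS1, Bow, KR2, OS2, Ni}]
\label{theorem:Floer}
An L-space has no co-orientable taut foliation. If $K$ is an L-space knot, then $K$ is fibered, and $S^3_r(K)$ is an L-space exactly when $r \geq 2g-1$.
\end{theorem}

By these two theorems, \emph{the degeneracy slope of a hyperbolic L-space knot is the positive integer $d$}.

\begin{theorem}[\cite{Li}]
\label{theorem:Li}
A closed, orientable, irreducible $3$-manifold with Heegaard genus two and left-orderable fundamental group has a co-orientable taut foliation.
\end{theorem}

\begin{theorem}[\cite{CaD, BB}]
\label{theorem:ZHS}
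An integer homology sphere with a co-orientable taut foliation has left-orderable fundamental group.
\end{theorem}

\begin{theorem}[\cite{Gre}]
\label{theorem:Greene}
If $p$ is a positive integer, $S^3_p(K)$ is a lens space, and $K$ is not a trefoil, then $2g-1 \leq p-2\sqrt{(4p+1)/5}$.
\end{theorem}

\section{Extending an Action from the Boundary}
\label{sec:Extending}

In this section $K$ is hyperbolic and fibered. We show that many actions of $P$ on $\QQ$ extend to $G$.

\subsection{Sheets}

Identify $S^1$ with $\RR/\ZZ$, preserving orientation, and fix a lift $\tilde c_0 \in \RR$ of $c_0$. If the action of $G$ is lifted to $\RR$, we get a homomorphism $\eps : P \to \ZZ$ defined by $\gamma \tilde c_0=\tilde c_0+\eps(\gamma)$.

The next lemma is the classical computation of the Euler number of a Fuchsian group. We include the proof because the sign matters.

\begin{lemma}
\label{lemma:Euler}
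For every integer $j$, the action of $G$ on $S^1$ has a lift to $\RR$ with $\eps(\mu)=j$. For every lift, $\eps(\lambda)=1-2g$.
\end{lemma}

\begin{proof}
The obstruction to lifting lies in $H^2(G;\ZZ)=H^2(M;\ZZ)=0$. A lift can be changed by any homomorphism from $G$ to the group of integer translations, so $\eps(\mu)$ can be prescribed.

Choose an ideal triangulation of the interior of $F$. It has $4g-2$ triangles and $6g-3$ edges. Lift it to $\HH^2$. For each oriented edge $f$, consider the positively oriented arc of $S^1$ from the initial cusp of $f$ to its terminal cusp, and choose a lift $[f^-,f^+] \subset \RR$ of this arc. Since $\pi_1(F)$ acts freely on oriented edges, we can make these choices equivariantly.

If $f_1,f_2,f_3$ run positively around a triangle, give the corner between $f_i$ and $f_{i+1}$ the integer $f_i^+-f_{i+1}^-$. The three arcs have total length $1$, so the three corner numbers add up to $1$. Similarly, writing $\bar f$ for the reverse of $f$, give the initial end of $f$ the integer $\bar f^{\,+}-f^-$. The numbers at the two ends of an edge add up to $1$. All of these numbers are invariant under $\pi_1(F)$.

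Let $f_k$, $k \in \ZZ$, be the edges leaving $c_0$, in positive order. Then $\lambda f_k=f_{k+N}$, where $N=12g-6$. We have
\[
f_{k+1}^- - f_k^- = \bigl(\bar f_{k+1}^{\,+}-f_k^-\bigr)-\bigl(\bar f_{k+1}^{\,+}-f_{k+1}^-\bigr),
\]
which is a corner number minus an end number. As $k$ runs from $0$ to $N-1$, each corner and each end of the triangulation of $F$ appears once. Therefore
\[
\eps(\lambda)=f_N^- - f_0^-=(4g-2)-(6g-3)=1-2g. \qedhere
\]
\end{proof}

For the rest of this section, fix a lift.

\begin{definition}
Let $D$ be a direction at $x \in T$. A \emph{sheet} of $D$ is a component of the preimage of $A(D)$ in $\RR$. We also call it a sheet \emph{at} $x$. A \emph{gap} of $D$ is a component of the complement of that preimage.
\end{definition}

The sheets at $x$ are disjoint intervals, so they are linearly ordered. Each gap of a direction at $x$ contains exactly one sheet of every other direction at $x$. The group $G$ permutes the sheets and respects their order.

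At $c_0$, write $(b,i)$ for the sheet of $D_b$ that lies in the interval $(\tilde c_0+i,\tilde c_0+i+1)$. Then
\begin{equation}
\label{eq:Index}
(b,i)<(b+1,i)<(b,i+1), \qquad \gamma\,(b,i)=(b+s(\gamma),\,i+\eps(\gamma)) \quad \text{for } \gamma \in P.
\end{equation}
The gap between $(b,i)$ and $(b,i+1)$ contains the sheets $(b+1,i)$ and $(b-1,i+1)$ of the two directions adjacent to $D_b$.

\begin{theorem}
\label{theorem:Extension}
Suppose that $(s,\eps) : P \to \ZZ^2$ is injective. Let $\chi : P \to \QQ$ be a homomorphism. Suppose there is a function $z : \ZZ^2 \to \QQ$ such that, for all $b$, $i$, and $\gamma \in P$,
\begin{enumerate}
\item[(Z1)] $z(b+s(\gamma),\,i+\eps(\gamma))=z(b,i)+\chi(\gamma)$;
\item[(Z2)] $z(b,i)<z(b+1,i)<z(b,i+1)$;
\item[(Z3)] $z(b+1,i) \neq z(b-1,i+1)$.
\end{enumerate}
Then the action of $P$ on $\QQ$ by the translations $y \mapsto y+\chi(\gamma)$ extends to an action of $G$ by order-preserving bijections.
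\end{theorem}

The plan is to attach an ordered set to each point of $T$, and to identify these sets with one another along segments. The proof occupies the rest of the section.

\subsection{Addresses}

Since $(s,\eps)$ is injective, $P$ acts freely on the sheets at $c_0$, with finitely many orbits. By (Z1), the differences between the quantities compared in (Z2) and (Z3) take only finitely many values, none of them zero. Choose an irrational number $\rho>0$ less than half of each of their absolute values, and put
\[
J(b,i)=\{y \in \QQ : |y-z(b,i)|<\rho\}.
\]

Let $L_{c_0}=\QQ$, with $P$ acting through $\chi$. Inducing from $P$ to $G$ gives an ordered set $L_c \cong \QQ$ for every cusp $c$, and order-preserving maps $h : L_c \to L_{hc}$ for $h \in G$. It also gives a convex subset $J(\sigma) \subset L_c$ for each sheet $\sigma$ at $c$, with $J(h\sigma)=hJ(\sigma)$. For sheets of one direction, or of two adjacent directions, the sets $J(\sigma)$ are disjoint and are ordered as the sheets are. For each direction they are unbounded above and below. We make no claim about the sets belonging to directions that are far apart; they may overlap.

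Let $\sigma$ be a sheet of a direction $D$ at $x$, and let $u \in D$. Let $D^-$ be the direction at $u$ that contains $x$. By \eqref{eq:Nest}, exactly one gap of $D^-$ has its interior in $\sigma$. Call it the \emph{gap of $\sigma$ at $u$}, and let $\tau<\tau'$ be the sheets of $D^-$ on its two sides. We define an ordered set of \emph{slots of $\sigma$ at $u$}.
\begin{itemize}
\item If $u$ is not a cusp, the slots are the sheets at $u$ lying in this gap, in their usual order.
\item If $u$ is a cusp, let $W$ be the part of $L_u$ between $J(\tau)$ and $J(\tau')$. The gap contains one sheet of each of the two directions adjacent to $D^-$, say $\sigma'$ and $\sigma''$. By (Z2) and (Z3), $J(\sigma')$ and $J(\sigma'')$ are disjoint convex subsets of $W$. Collapse each of them to a point, and name these points $\sigma'$ and $\sigma''$. The resulting ordered set is the set of slots. The slots other than $\sigma'$ and $\sigma''$ are called \emph{labels}. By the choice of $\rho$, they form three convex subsets, each isomorphic to $\QQ$.
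\end{itemize}

\begin{definition}
An \emph{address} of $\sigma$ is a pair $(v,y)$, where $v \in D$ is a cusp, the segment $[x,v]$ is legal, and $y$ is a label of $\sigma$ at $v$. Let $I(\sigma)$ be the set of addresses of $\sigma$.
\end{definition}

An address $(v,y)$ \emph{selects} a slot at each point $u \in (x,v]$. At $v$ it selects $y$. At $u \neq v$ it selects the sheet, in the gap of $\sigma$ at $u$, of the direction containing $v$. This sheet is a slot because $[x,v]$ is legal.

Given distinct addresses $(v,y)$ and $(v',y')$, let $u$ be the last point of $[x,v] \cap [x,v']$. We have $u \neq x$, since $v$ and $v'$ both lie in $D$. The two addresses select the same slots before $u$, and different slots at $u$. Order the addresses as these two slots are ordered. This is a lexicographic order, so it makes $I(\sigma)$ a linearly ordered set. Every $h \in G$ induces an isomorphism $I(\sigma) \to I(h\sigma)$.

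\begin{lemma}
\label{lemma:Cantor}
The ordered set $I(\sigma)$ is isomorphic to $\QQ$.
\end{lemma}

\begin{proof}
It is countable. To see that it is nonempty, take a cusp $w \in D$. Let $v$ be the first illegal turn of $[x,w]$, which exists by Lemma \ref{lemma:Finite} unless $[x,w]$ is legal; in that case let $v=w$. Then $[x,v]$ is legal, and there are labels at $v$.

Finally, fix an address $(v,y)$, and let $y'$ run through the convex set of labels that contains $y$. The addresses $(v,y')$ form a convex subset of $I(\sigma)$ that is isomorphic to $\QQ$. Since every address lies in such a subset, $I(\sigma)$ is dense and has no endpoints.
\end{proof}

The group $G$ acts freely on the set of all sheets at cusps. For one such sheet $\sigma$ in each orbit, choose an isomorphism $J(\sigma) \cong I(\sigma)$, and spread these choices around by $G$. Now define, for $x \in T$,
\[
\Lambda_x=
\begin{cases}
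L_x & \text{if $x$ is a cusp},\\
\displaystyle\bigoplus_{\sigma \text{ a sheet at } x} I(\sigma) & \text{otherwise}.
\end{cases}
\]
In either case, each sheet $\sigma$ at $x$ has a convex subset of $\Lambda_x$ that is identified with $I(\sigma)$. We denote this subset by $I(\sigma)$ as well. The group $G$ acts by isomorphisms $\Lambda_x \to \Lambda_{hx}$ that respect these identifications.

Let $\sigma<\sigma'$ be sheets at $x$. If $x$ is a cusp, assume that their directions are equal or adjacent. Then $I(\sigma)<I(\sigma')$ in $\Lambda_x$, and we write $\Lambda_x(\sigma,\sigma')$ for the set of points lying strictly between these two subsets.

\begin{lemma}
\label{lemma:Beyond}
Let $\sigma$ be a sheet of the direction $D$ at $x$. Let $u \in D$, with $[x,u]$ legal, and let $\tau<\tau'$ be the sheets bounding the gap of $\sigma$ at $u$. Then the addresses $(v,y)$ of $\sigma$ with $u \in [x,v]$ form an ordered set isomorphic to $\Lambda_u(\tau,\tau')$. The isomorphism sends $(u,y)$ to $y$. It sends an address $(v,y)$ that selects a sheet $\sigma'$ at $u$ to the point $(v,y)$ of $I(\sigma') \subset \Lambda_u$.
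\end{lemma}

\begin{proof}
Let $\sigma'$ be a sheet that is a slot of $\sigma$ at $u$, and let $w$ lie in its direction. Then $[x,w]$ is legal if and only if $[u,w]$ is. Since $\sigma' \subset \sigma$, the two sheets have the same gap at $w$, and so the same slots there. Hence the addresses of $\sigma$ that select $\sigma'$ are exactly the addresses of $\sigma'$, in the same order.

The set in question is therefore obtained from the slots of $\sigma$ at $u$ by replacing each sheet $\sigma'$ with $I(\sigma')$. By construction, this is $\Lambda_u(\tau,\tau')$.
\end{proof}

\subsection{Transport}

Let $[x,x']$ be a nondegenerate legal segment. We construct an isomorphism $\Phi_{x,x'} : \Lambda_x \to \Lambda_{x'}$ by cutting both sets into the same pieces.

Number the sheets of the direction at $x$ toward $x'$ as $\sigma_k(x)$, $k \in \ZZ$, in increasing order. For $u \in (x,x']$, let $\tau_k(u)<\tau_{k+1}(u)$ be the sheets bounding the gap of $\sigma_k(x)$ at $u$. These are the sheets of the direction at $u$ toward $x$. For $u \in (x,x')$, let $\sigma_k(u)$ be the sheet between them that belongs to the direction toward $x'$. As the segment is legal, the following sets, some of which may be empty, are defined:
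\begin{align*}
B_k(u)&=\Lambda_u(\tau_k(u),\sigma_k(u)), & B'_k(u)&=\Lambda_u(\sigma_k(u),\tau_{k+1}(u)) \qquad (u \in (x,x')),\\
C_k&=\Lambda_x(\sigma_{k-1}(x),\sigma_k(x)), & C'_k&=\Lambda_{x'}(\tau_k(x'),\tau_{k+1}(x')).
\end{align*}
Write $\fsum$ for a sum in which the index moves along the segment from $x$ toward $x'$, and $\bsum$ for a sum in the opposite order.

Let $u \in [x,x')$, and sort the addresses $(v,y)$ of $\sigma_k(u)$ according to the last point $w$ of $[u,v] \cap [u,x']$. By Lemma \ref{lemma:Beyond}, those with $w=x'$ form a copy of $C'_k$. Those with a given $w \in (u,x')$ form a copy of $B_k(w) \cup B'_k(w)$. The addresses that continue along the segment past $w$ select $\sigma_k(w)$, so they lie above $B_k(w)$ and below $B'_k(w)$. Thus
\begin{equation}
\label{eq:Forward}
I(\sigma_k(u)) = \fsum_{w \in (u,x')} B_k(w) \;\oplus\; C'_k \;\oplus\; \bsum_{w \in (u,x')} B'_k(w).
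\end{equation}
Now let $u \in (x,x']$. At each $w \in [x,u)$, the gap of $\tau_k(u)$ is bounded by $\sigma_{k-1}(w)$ and $\sigma_k(w)$. So the same argument, read backward along the segment, gives
\begin{equation}
\label{eq:Backward}
I(\tau_k(u)) = \bsum_{w \in (x,u)} B'_{k-1}(w) \;\oplus\; C_k \;\oplus\; \fsum_{w \in (x,u)} B_k(w).
\end{equation}

On the other hand, we have
\begin{gather*}
\Lambda_x=\bigoplus_{k \in \ZZ} \bigl(C_k \oplus I(\sigma_k(x))\bigr), \qquad
\Lambda_{x'}=\bigoplus_{k \in \ZZ} \bigl(I(\tau_k(x')) \oplus C'_k\bigr),\\
\Lambda_u=\bigoplus_{k \in \ZZ} \bigl(I(\tau_k(u)) \oplus B_k(u) \oplus I(\sigma_k(u)) \oplus B'_k(u)\bigr) \qquad (u \in (x,x')).
\end{gather*}
Substitute \eqref{eq:Forward} and \eqref{eq:Backward}. In all three cases the result is the same ordered set,
\[
\Theta(x,x')=\bigoplus_{k \in \ZZ} \Bigl( C_k \;\oplus\; \fsum_{w \in (x,x')} B_k(w) \;\oplus\; C'_k \;\oplus\; \bsum_{w \in (x,x')} B'_k(w) \Bigr).
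\]
So we have isomorphisms $\Psi_u : \Lambda_u \to \Theta(x,x')$ for all $u \in [x,x']$. Define $\Phi_{x,x'}=\Psi_{x'}^{-1} \circ \Psi_x$. The construction is $G$-equivariant. It is also symmetric in $x$ and $x'$, so $\Phi_{x',x}=\Phi_{x,x'}^{-1}$.

\begin{lemma}
\label{lemma:Additive}
If $[x,x']$ is legal and $u \in (x,x')$, then $\Phi_{x,x'}=\Phi_{u,x'} \circ \Phi_{x,u}$.
\end{lemma}

\begin{proof}
The set $\Theta(x,x')$ is obtained from $\Theta(x,u)$ by subdividing each of its summands
\[
\Lambda_u(\tau_k(u),\tau_{k+1}(u))=B_k(u) \oplus I(\sigma_k(u)) \oplus B'_k(u)
\]
according to \eqref{eq:Forward}. We claim that this identification carries the maps $\Psi_u$ and $\Psi_x$ of the segment $[x,u]$ to those of $[x,x']$.

For $\Psi_u$ this holds by definition. For $\Psi_x$, the only points to check are the addresses $(v,y)$ of $\sigma_k(x)$ that select $\sigma_k(u)$. Lemma \ref{lemma:Beyond} sends such an address to the same pair $(v,y)$ in $I(\sigma_k(u))$. The point at which $[x,v]$ leaves the segment is the point at which $[u,v]$ leaves it, and $\sigma_k(x)$ and $\sigma_k(u)$ have the same gap there. So the two instances of \eqref{eq:Forward} send $(v,y)$ to the same element, as claimed.

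It follows that $\Phi_{x,u}=\Psi_u^{-1} \circ \Psi_x$. Symmetrically, $\Phi_{u,x'}=\Psi_{x'}^{-1} \circ \Psi_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Extension}]
By Lemma \ref{lemma:Finite}, any segment $[x,x']$ can be divided into finitely many legal segments. Define $\Phi_{x,x'}$ by composing their maps, and let $\Phi_{x,x}$ be the identity. By Lemma \ref{lemma:Additive}, the result does not depend on the subdivision.

These maps compose correctly along any segment, and $\Phi_{x',x}=\Phi_{x,x'}^{-1}$. Any three points of a tree span a tripod, so passing through its center gives
\[
\Phi_{x',x''} \circ \Phi_{x,x'}=\Phi_{x,x''} \qquad \text{for all } x,x',x'' \in T.
\]
Also $h \circ \Phi_{x,x'}=\Phi_{hx,hx'} \circ h$ for $h \in G$.

For $y \in \Lambda_{c_0}=\QQ$, put $h \cdot y=\Phi_{hc_0,c_0}(hy)$. Then
\[
h_1 \cdot (h_2 \cdot y)=\Phi_{h_1c_0,c_0}\bigl(\Phi_{h_1h_2c_0,\,h_1c_0}(h_1h_2y)\bigr)=(h_1h_2) \cdot y.
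\]
So $G$ acts on $\QQ$ by order-preserving bijections. An element $\gamma \in P$ fixes $c_0$, and hence $\gamma \cdot y=y+\chi(\gamma)$.
\end{proof}

\section{Ordering the Surgeries}
\label{sec:Surgeries}

It remains to choose $\chi$ so that it kills the surgery slope.

\begin{proposition}
\label{prop:Criterion}
Let $K$ be hyperbolic and fibered, and let $\alpha \in P$ be primitive, with $|s(\alpha)| \notin \{0,2\}$. Suppose that, for some lift of the circle action and some $\theta \in (0,1)$, the homomorphism $\chi=\theta s+\eps$ is nonzero and vanishes on $\alpha$. Then the filling of $M$ along $\alpha$ is irreducible and has left-orderable fundamental group.
\end{proposition}

\begin{proof}
Put $n=|s(\alpha)|$. Since $\chi(\alpha)=0$, the number $n\theta$ is an integer. So $\theta$ is rational and $n \neq 1$, which leaves $n \geq 3$. The kernel of $\chi$ is $\langle \alpha \rangle$, and $s$ is injective on this subgroup. Therefore $(s,\eps)$ is injective. Let $\Gamma \subset \ZZ^2$ be its image, a subgroup of finite index.

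If $\theta \neq 1/2$, then $z(b,i)=\theta b+i$ satisfies (Z1), (Z2), and (Z3).

Suppose that $\theta=1/2$. Then $(2,-1) \notin \Gamma$. Indeed, an element of $P$ mapping to $(2,-1)$ would lie in the kernel of $\chi$. It would then be a power of $\alpha$, so $n$ would divide $2$. Choose an injective function $\eta : \ZZ^2/\Gamma \to \QQ \cap (0,1/4)$, and put
\[
z(b,i)=\tfrac{1}{2}b+i+\eta(b,i).
\]
Then (Z1) holds because $\eta$ is $\Gamma$-invariant, and (Z2) holds because $\eta$ is small. The pairs $(b+1,i)$ and $(b-1,i+1)$ lie in different cosets of $\Gamma$, so (Z3) holds as well.

In either case, Theorem \ref{theorem:Extension} gives an order-preserving action of $G$ on $\QQ$. It is nontrivial since $\chi \neq 0$, and $\alpha$ acts as the identity. So it descends to a nontrivial action of $G/\langle\langle\alpha\rangle\rangle$. The filling is irreducible by Theorem \ref{theorem:GO}, and Theorem \ref{theorem:BRW} applies.
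\end{proof}

From now on we abbreviate $e=2g-1$.

\begin{proof}[Proof of Theorem \ref{theorem:Main}]
The slope $r=0$ was dealt with after Theorem \ref{theorem:BRW}, so assume that $r=p/q \neq 0$. Let $\alpha=\mu^p\lambda^q$. We have $s(\mu)=-1$ and $s(\lambda)=d$, so $|s(\alpha)|=q\,|d-r|$. In each of the three cases $|d-r|>1$. Thus $s(\alpha) \neq 0$, and $|s(\alpha)|=2$ would force $q=1$ and $r=d \pm 2$, which is excluded.

Take the lift with $\eps(\mu)=j$. By Lemma \ref{lemma:Euler}, the homomorphism $\chi=\theta s+\eps$ satisfies
\[
\chi(\mu)=j-\theta, \qquad \chi(\lambda)=d\theta-e.
\]
It is nonzero whenever $\theta \in (0,1)$, and it vanishes on $\alpha$ exactly when
\[
\theta=\frac{e-jr}{d-r}.
\]
By Proposition \ref{prop:Criterion}, it suffices to find an integer $j$ for which this number lies in $(0,1)$. For $r<d$, the condition is
\begin{equation}
\label{eq:Below}
jr<e \qquad \text{and} \qquad (j-1)r>e-d.
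\end{equation}
For $r>d$, both inequalities are reversed.

In case (1) with $r<0$, take the least $j$ with $jr<e$. Then $(j-1)r \geq e>e-d$. In case (1) with $r>0$, take the greatest $j$ with $jr<e$. Then $(j-1)r \geq e-2r>e-d$.

In case (2), take $j=1$. Then \eqref{eq:Below} says that $r<e$ and $e<d$. In case (3), again take $j=1$. The reversed inequalities say that $r>e$ and $e>d$.
\end{proof}

For example, the $(-2,3,7)$-pretzel knot has $e=9$ and $d=18$. For $r=6$ and $j=1$ we get $\theta=1/4$. The sheets $(b+4,i)$ and $(b,i+1)$ are then assigned the same interval, so the overlaps allowed in Theorem \ref{theorem:Extension} do occur.

\begin{proof}[Proof of Corollary \ref{cor:Interval}]
We may assume that $r \neq 0$. Suppose first that the degeneracy slope is a positive integer $d$, and that $r<1$. Since $d \geq 2$, we have $r<d/2$ and $r \neq d \pm 2$, so Theorem \ref{theorem:Main}(1) applies. A negative degeneracy slope is handled by mirroring.

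Now suppose that the degeneracy slope is $\infty$, so that $s(\mu)=0$, and let $0<|r|<1$. Then $s(\alpha)=dq \neq 0$. If $dq=2$, then $r=\pm 1/2$. In that case $S^3_r(K)$ is an integer homology sphere, and we are done by Theorems \ref{theorem:Roberts} and \ref{theorem:ZHS}.

Otherwise, choose an integer $j$ with $e-1<jr<e$, which is possible because $|r|<1$. Since $e \geq 1$, we have $j \neq 0$. Take the lift with $\eps(\mu)=j$, and put $\theta=(e-jr)/d \in (0,1)$. Then $\chi(\mu)=j \neq 0$ and $\chi(\lambda)=d\theta-e=-jr$, so $\chi(\alpha)=0$. Apply Proposition \ref{prop:Criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lens}]
The knot $K$ is an L-space knot, and so it is fibered. Let $r<e$. As before, we may assume that $r \neq 0$.

Suppose that $K$ is hyperbolic. Its degeneracy slope is the positive integer $d$, and its lens space slope is an integer $p$ by the Cyclic Surgery Theorem \cite{CGLS}. A lens space has finite fundamental group, so Theorem \ref{theorem:GO} gives $|d-p| \leq 1$. The inequality of Theorem \ref{theorem:Greene} rules out $p=1$, and for $p \geq 2$ it gives $p-e>2$. Hence $p \geq e+3$, and
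\[
d \geq e+2.
\]
Therefore $r<e \leq d-2$, and Theorem \ref{theorem:Main}(2) applies.

Suppose that $K$ is not hyperbolic. Then it is a torus knot or a $2$-cable of a torus knot, and its only reducible surgery is a connected sum of lens spaces \cite{Mos, BL, Wu}. That surgery is an L-space, while $S^3_r(K)$ is not, by Theorem \ref{theorem:Floer}. So $S^3_r(K)$ is an irreducible graph manifold that is not an L-space. The L-space conjecture is known for graph manifolds \cite{BC, HRRW}, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Berge}]
Corollary \ref{cor:Lens} shows that (1) implies (2). Assume (2). Since $K$ has tunnel number one, $S^3_r(K)$ has Heegaard genus at most two. The genus is exactly two, because the manifold is irreducible with infinite fundamental group. So Theorem \ref{theorem:Li} gives (3). By Theorem \ref{theorem:Floer}, (3) implies (4), and (4) implies (1).
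\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Tunnel}]
The degeneracy slope of $K$ is the positive integer $d$. The preceding proof shows that (2) $\Rightarrow$ (3) $\Rightarrow$ (4) $\Rightarrow$ (1) for irreducible surgeries on any tunnel number one L-space knot.

Suppose that $d<e$, and take an integer $r>e+2$. Then $S^3_r(K)$ is irreducible by Theorem \ref{theorem:GO}, and its group is left-orderable by Theorem \ref{theorem:Main}(3). So (2) holds and (1) fails, a contradiction. Hence $d \geq e$.

If $d \geq e+2$, then every $r<e$ satisfies the hypotheses of Theorem \ref{theorem:Main}(2). Thus (1) implies (2), and the four conditions are equivalent.
\end{proof}

\end{document}
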